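\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}

\title[Knot complements with hidden symmetries]{Knot complements with hidden symmetries: no arithmetic limits, but infinitely many of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mondal showed, with computer assistance, that no link complement made of at most $25$ regular ideal tetrahedra is a geometric limit of knot complements with hidden symmetries. We prove this for every arithmetic hyperbolic $3$-manifold, and hence for every tetrahedral link. We also show that it fails for general hyperbolic links: there are infinitely many hyperbolic knot complements in $S^3$, of bounded volume, with hidden symmetries. This disproves a conjecture of Chesebro, DeBlois and Mondal. Neither proof uses a computer.
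\end{abstract}

\maketitle

\section{Introduction}

Manifolds and orbifolds are orientable, hyperbolic ones have finite volume, and knot complements are taken in $S^3$. A hyperbolic manifold $\HH^3/\Pi$ has \emph{hidden symmetries} if the commensurator of $\Pi$ in $\PSL_2(\C)$ is larger than its normalizer. A sequence of one-cusped Dehn fillings of a multi-cusped manifold $N$ \emph{converges} to $N$ if the filling coefficients tend to infinity on every filled cusp. We write $v_0$ for the volume of the regular ideal tetrahedron.

\subsection*{Previous results}
Neumann and Reid \cite{NR} asked whether the figure-eight knot and the two dodecahedral knots of Aitchison and Rubinstein are the only hyperbolic knots with hidden symmetries. DeBlois, Gharagozlou and Hoffman \cite{DGH} found four more in 2025. To our knowledge these seven knots, in four commensurability classes, were the only known examples up to mirror image. They leave open the following conjecture \cite[Conjecture 0.1]{CDM}.

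\begin{conjecture}[Chesebro--DeBlois--Mondal]
For each $v>0$, only finitely many hyperbolic knot complements of volume less than $v$ have hidden symmetries.
\end{conjecture}

Equivalently, no sequence of knot complements with hidden symmetries converges to a link complement \cite{CDHMMW}. Large families of knots are excluded in \cite{CDM,HMW}, and two-bridge links are excluded as limits in \cite{CDHMMW}.

Because of their cusp shapes, \emph{tetrahedral} manifolds, which are glued from regular ideal tetrahedra, are natural candidates for such a limit. The main theorem of Mondal's paper \cite{M1} excludes the $882$ multi-cusped homology link complements in the census \cite{FGGTV} of tetrahedral manifolds with at most $25$ tetrahedra. That paper also excludes two infinite families of tetrahedral links, and all links of volume at most $8v_0$.

For four particular arithmetic manifolds one knows exactly which fillings are covered by knot complements with hidden symmetries. They are the complements of the Whitehead link \cite{NR} and of $6^2_2$ \cite{CDHMMW}, and the sisters of these two \cite{M2}.

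\subsection*{New results}

\begin{mainthm}\label{A}
Let $N$ be an arithmetic hyperbolic $3$-manifold with at least two cusps. Let $N_n$ be one-cusped hyperbolic Dehn fillings converging to $N$, with orbifold fillings allowed. Then only finitely many $N_n$ are commensurable with a hyperbolic knot complement that has hidden symmetries.
\end{mainthm}

Tetrahedral manifolds are arithmetic (see \S\ref{tess}), so we obtain Mondal's theorem with no bound on the number of tetrahedra.

\begin{corollary}
Let $N$ be any tetrahedral manifold with at least two cusps. A sequence of hyperbolic knot complements converging to $N$ has only finitely many members with hidden symmetries.
\end{corollary}

Our second theorem shows that the arithmeticity hypothesis cannot be dropped.

\begin{mainthm}\label{B}
For every $r\ge1$ there is a hyperbolic link $K'\cup U\subset S^3$, where $U$ is an unlink with at least $r$ components, with the following property. Filling the cusps of $U$ gives a sequence of hyperbolic knot complements $M_n$ converging to $S^3-(K'\cup U)$, each of which is a $12$-fold cover of an orbifold with an $S^2(3,3,3)$ cusp. Every $M_n$ has hidden symmetries.
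\end{mainthm}

\begin{corollary}\label{false}
The Chesebro--DeBlois--Mondal conjecture is false. For some $v$, infinitely many commensurability classes contain a knot complement with hidden symmetries and volume less than $v$. There are also knot complements with hidden symmetries of arbitrarily large volume.
\end{corollary}

We do not compute $v$, nor an explicit bound on the exceptional fillings in Theorem~\ref{A}.

Both proofs concern the Bianchi orbifold $O=\HH^3/\PSL_2(\Z[e^{2\pi i/3}])$. For Theorem~\ref{A} we show that every proper cover of $O$ with exactly one rigid cusp contains a circle of singular edges of order $2$. This circle survives Dehn filling and obstructs covers by knot complements. The use of the singular graph together with ``cusp killing'' follows Hoffman \cite{H1,H2} and Mondal \cite{M1}. The reduction to a Bianchi group is in the spirit of Reid \cite{Re}.

For Theorem~\ref{B} we use the irregular $12$-fold cover of $O$ by the figure-eight knot complement. We find an essential curve in $O$ such that \emph{one} of its lifts bounds a disc in $S^3$ missing the other lifts. Iterated commutators, as in Milnor's Brunnian links \cite{Mi}, then give an essential curve whose \emph{entire} preimage is an unlink. Twisting along this curve changes $O$ and the knot, but changes neither the cusp of $O$ nor $S^3$.

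\section{Preliminaries}

\subsection{Quoted results}
A cusp is \emph{rigid} if its cross-section is $S^2(3,3,3)$, $S^2(2,3,6)$ or $S^2(2,4,4)$. The other cusps have cross-section a torus or $S^2(2,2,2,2)$. Such a cusp, with group $P$, can be filled along any nontrivial translation $\pm\beta\in P$. One glues in a solid torus quotient with fundamental group $P/\langle\beta\rangle$. Fundamental groups of orbifolds are always orbifold fundamental groups.

Besides classical $3$-manifold topology and basic facts about Kleinian groups, we use the following.

\begin{enumerate}
\item[(F1)] The commensurator of a non-arithmetic lattice is a lattice (Margulis). A non-arithmetic hyperbolic knot complement has hidden symmetries if and only if its commensurator quotient has a rigid cusp \cite[Proposition 9.1]{NR}.

\item[(F2)] A hyperbolic knot complement covers no orbifold with an $S^2(2,4,4)$ cusp \cite[Theorem 1.1]{H2}.

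\item[(F3)] Suppose that one-cusped hyperbolic orbifold fillings $N_n$ converge to a hyperbolic manifold $N$, and that each $N_n$ covers an orbifold $Q_n$ with a rigid cusp. After passing to a subsequence, there is a cover $N\to Q$ such that $Q$ has exactly one rigid cusp, this cusp has connected preimage, and each $Q_n$ is obtained by filling all the other cusps of $Q$ \cite[Theorem 2.6]{CDHMMW}.

\item[(F4)] Filling non-rigid cusps of a hyperbolic orbifold with sufficiently large coefficients gives hyperbolic orbifolds. Their volumes are smaller than the original volume, and tend to it as the coefficients tend to infinity (Thurston; see \cite{DM}).

\item[(F5)] A non-cocompact arithmetic lattice is conjugate to a subgroup of $\PGL_2(k)$ commensurable with $\PSL_2(\mathcal O_k)$, for some imaginary quadratic field $k$. There are only finitely many arithmetic $3$-orbifolds of bounded volume (Borel). See \cite[Chapters 8 and 11]{MR}.

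\item[(F6)] A compact irreducible $3$-orbifold is cut into irreducible atoroidal pieces by a finite maximal family of disjoint, non-parallel, essential toric suborbifolds \cite[Chapter 3]{BMP}. A compact irreducible atoroidal $3$-orbifold with nonempty singular set and nonempty incompressible toric boundary is hyperbolic, Seifert fibred, or an $I$-bundle over a Euclidean $2$-orbifold \cite{BLP}.

\item[(F7)] The meridian is the only slope on a nontrivial knot exterior whose filling is $S^3$ \cite{GL}.
\end{enumerate}

\subsection{The tetrahedral tessellation}\label{tess}
Put $\omega=e^{2\pi i/3}$, $R=\Z[\omega]$ and $\Gamma_3=\PSL_2(R)$. Let $\T$ be the tessellation of $\HH^3$ generated by reflections in the faces of the regular ideal tetrahedron $(0,1,1+\omega,\infty)$. The tetrahedra with a vertex at $\infty$ lie over the unit triangles of the lattice $R$.

It is classical that the orientation-preserving symmetry group of $\T$ is $\PGL_2(R)$, which contains $\Gamma_3$ with index two. In particular, tetrahedral manifolds cover $\HH^3/\PGL_2(R)$ and are arithmetic \cite{FGGTV}.

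Colour the tetrahedra black and white so that neighbours across a face have different colours. For a tetrahedron $\Delta$, let $A(\Delta)\cong A_4$ be its rotation group.

\begin{lemma}\label{gen}
The group $\Gamma_3$ is the colour-preserving subgroup of $\PGL_2(R)$. If $\Delta$ and $\Delta'$ are neighbours, then $A(\Delta)$ and $A(\Delta')$ generate $\Gamma_3$.
\end{lemma}

\begin{proof}
Let $H=\langle A(\Delta),A(\Delta')\rangle$, which preserves colours. The set $H\Delta\cup H\Delta'$ contains all four neighbours of each of its members, so it contains every tetrahedron. Thus $H$ is transitive on each colour and contains the full stabilizer of $\Delta$. It is therefore the colour-preserving subgroup, which has index two. Since $A_4$ has no subgroup of index two, $H\subset\Gamma_3$. Hence $H=\Gamma_3$.
\end{proof}

The group $\Gamma_3$ is transitive on the vertices and on the edges of $\T$. The stabilizer of $\infty$ is
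\[
P_3=\{z\mapsto\omega^jz+x: j\in\Z,\ x\in R\},
\]
and $\C/P_3=S^2(3,3,3)$. The three cone points come from the lattice points, the centres of the black triangles, and the centres of the white triangles.

The stabilizer of the edge $e=(0,\infty)$ is the group $S_3$ generated by $z\mapsto\omega z$ and $z\mapsto-1/z$. The stabilizer of a point of $\HH^3$ on no edge preserves a tetrahedron, by Lemma~\ref{gen}. So every point stabilizer lies in an edge stabilizer $S_3$ or in some $A(\Delta)$.

\section{Proof of Theorem \ref{A}}

\begin{proposition}\label{circle}
Let $\Gamma$ be a proper finite-index subgroup of $\Gamma_3$ such that $Q=\HH^3/\Gamma$ has exactly one rigid cusp. Then the singular set of $Q$ contains an embedded circle made of edges labelled $2$.
\end{proposition}

\begin{proof}
The singular edges, among which we count circle components, have label $2$ or $3$. The vertices have type $(2,2,2)$, $(2,2,3)$ or $(2,3,3)$. One cusp is $S^2(3,3,3)$ and the others are tori. Let $\Sigma_i$ be the union of the closed edges labelled $i$.

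The set $\Sigma_3$ is a $1$-manifold with exactly three noncompact ends, and its boundary points are the $(2,2,3)$ vertices. The number of these vertices is therefore odd, so $\Sigma_2\ne\emptyset$. The graph $\Sigma_2$ is compact, and its vertices of valence one are the $(2,3,3)$ vertices.

Suppose that $\Sigma_2$ contains no circle. Then it has at least two vertices of valence one. Call a tetrahedron $\Delta$ \emph{full} if $A(\Delta)\subset\Gamma$. The $(2,3,3)$ vertices are the images of the centres of the full tetrahedra, so
\begin{equation}\label{two}
\text{there are at least two $\Gamma$-orbits of full tetrahedra.}
\end{equation}

Call a tetrahedron \emph{special} if an element of order $3$ in $\Gamma$ preserves it. Fix a full tetrahedron $\Delta$ and a neighbour $\Delta'$. Both are special, since $A(\Delta)$ contains the rotation of order $3$ of their common face.

Conjugate in $\Gamma_3$ so that $\infty$ lies over the rigid cusp, and let $P=\Gamma\cap P_3$. An element of order $3$ in $\Gamma$ preserving a tetrahedron fixes one of its vertices, and that vertex must lie over the rigid cusp. So every special tetrahedron is $\Gamma$-equivalent to one that has a vertex at $\infty$ and lies over a triangle whose centre gives a cone point of $\C/P$.

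Consider the covering $\C/P\to\C/P_3$ between two copies of $S^2(3,3,3)$. The number of cone points over a given cone point is congruent to the degree modulo $3$. These three numbers sum to $3$, so they are $(1,1,1)$ or a permutation of $(3,0,0)$. There are special tetrahedra of both colours, so they are $(1,1,1)$.

It follows that there is just one $\Gamma$-orbit of special tetrahedra of each colour. These are the orbits of $\Delta$ and $\Delta'$. By \eqref{two}, $\Delta'$ is full. Lemma~\ref{gen} now gives $\Gamma=\Gamma_3$, a contradiction.
\end{proof}

The next theorem places no condition on the filling coefficients.

\begin{theorem}\label{nofill}
Let $Q$ be an arithmetic $3$-orbifold with at least two cusps, exactly one of which is rigid. Let $Q'$ be a hyperbolic orbifold obtained by filling all the non-rigid cusps. Then no hyperbolic knot complement covers $Q'$.
\end{theorem}

\begin{proof}
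Write $\Gamma=\pi_1Q$ and $\Gamma'=\pi_1Q'$, and suppose that a knot group $\Pi$ has finite index in $\Gamma'$. Let $P$ be the group of the rigid cusp, viewed in either $\Gamma$ or $\Gamma'$. A knot complement has one cusp, and its group is normally generated by a meridian. Hence
\begin{equation}\label{kill}
\Gamma'=\Pi P,\qquad\text{and $\Pi$ is generated by conjugates of a translation in $P$.}
\end{equation}

\emph{Step 1: reduction to a subgroup of $\Gamma_3$.}
By (F5), take $\Gamma\subset\PGL_2(k)$ with $P$ fixing $\infty$. By (F2), $P$ contains a rotation $z\mapsto\omega z+x$. So $k=\mathbb Q(\omega)$.

Consider the determinant $\delta:\Gamma\to k^*/(k^*)^2$. It kills parabolic elements, because their matrices satisfy $\det=(\operatorname{tr}/2)^2$. The kernel of $\Gamma\to\Gamma'$ is generated by parabolic elements, so $\delta$ descends to $\Gamma'$. By \eqref{kill}, $\delta(\Pi)=1$ and the image of $\delta$ is $\delta(P)$. The map $z\mapsto uz+x$ has determinant $u$. In $k$, the number $\omega$ is a square and $-1$ is not.

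Thus $\delta$ is trivial if the rigid cusp is $S^2(3,3,3)$. If it is $S^2(2,3,6)$, then $\delta$ has image of order two, and we replace $Q$ and $Q'$ by the corresponding double covers. The rigid cusp lifts to a single $S^2(3,3,3)$ cusp, the other cusps lift to non-rigid cusps, and the knot complement still covers $Q'$. Also, $Q$ is still an open suborbifold of $Q'$.

We may therefore assume that the rigid cusp is $S^2(3,3,3)$ and that $\Gamma\subset\PSL_2(k)$. Since $\Gamma$ is commensurable with $\Gamma_3$, the module $R^2\subset k^2$ has only finitely many translates under the preimage of $\Gamma$ in $\mathrm{SL}_2(k)$. Their sum is invariant, and it is free of rank two because $R$ is a principal ideal domain. After conjugation, $\Gamma\subset\Gamma_3$. The inclusion is proper because $Q$ has more than one cusp.

\emph{Step 2: a mod $2$ obstruction.}
The group $P$ is generated by elements of order $3$. By \eqref{kill}, every homomorphism $\Gamma'\to\Z/2$ is therefore trivial. In particular, the underlying manifold $|Q'|$ has $H_1(|Q'|;\Z/2)=0$.

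Proposition~\ref{circle} gives a circle $C$ of edges labelled $2$ in $Q\subset Q'$. It bounds a mod $2$ chain in $|Q'|$. Intersection with this chain defines a homomorphism to $\Z/2$ on the fundamental group of the nonsingular part of $Q'$. This homomorphism is nontrivial on the meridians of the edges in $C$, and trivial on the meridians of all other singular edges. The edges in $C$ have label $2$, so it descends to a surjection $\Gamma'\to\Z/2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Otherwise, pass to a subsequence in which every $N_n$ is commensurable with a knot complement that has hidden symmetries. By (F4), each isometry type occurs only finitely often. By (F5), we may assume that every $N_n$ is non-arithmetic.

By (F1), the commensurator quotient $Q_n$ of $N_n$ has a rigid cusp and is covered by a hyperbolic knot complement. By (F3), a subsequence of the $Q_n$ is obtained by filling the non-rigid cusps of an orbifold $Q$ covered by $N$. This $Q$ is arithmetic and has exactly one rigid cusp. It has another cusp, since $N$ has at least two cusps and the rigid cusp has connected preimage. This contradicts Theorem~\ref{nofill}.
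\end{proof}

\section{Essential links whose preimages are unlinks}

Let $K$ be the figure-eight knot. By Riley \cite{Ri}, its group is the subgroup $\Pi$ of index $12$ in $\Gamma_3$ generated by the two meridians
\[
a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
b=\begin{pmatrix}1&0\\-\omega&1\end{pmatrix}.
\]
From now on, $O$ is the compact orbifold obtained from $\HH^3/\Gamma_3$ by removing a small open cusp neighbourhood, and $\Sigma$ is its singular set. We have $\partial O=S^2(3,3,3)$ and a $12$-fold orbifold cover
\[
p:E\to O,
\]
where $E=S^3-\nu(K)$ is the knot exterior. Here $\nu$ denotes an open tubular neighbourhood. Over $O-\Sigma$, the map $p$ is an ordinary covering.

\subsection{One lift that bounds a disc}

\begin{lemma}\label{seed}
There is a splitting $S^3=V\cup_S W$ along a closed surface with the following properties.
\begin{enumerate}
\item $W=p^{-1}(B)$ for a compact suborbifold $B\subset\Int O$. The manifold $W$ is connected, and $\pi_1W\to\Pi$ is onto.
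\item Some simple closed curve $c\subset\partial B-\Sigma$ represents a loxodromic element and has a lift $c'\subset S$ such that $c'$ bounds a disc in $V$ and $p:c'\to c$ is a homeomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the union of the $\Gamma_3$-translates of the horoball of height $2$ at $\infty$ and thin tubes, of equal radius, about all edges of $\T$. Its boundary $\widetilde S$ is a $\Gamma_3$-invariant surface made of perforated horospheres and annuli. The surface $S=\widetilde S/\Pi$ splits $S^3$. One side $V$ is a solid torus about $K$ with $1$-handles attached along the edges. The other side $W$ has invariant and connected preimage in $\HH^3$, namely a thickening of the dual graph of $\T$. This proves (1).

\emph{An invariant system of curves.}
We construct a $\Gamma_3$-invariant embedded $1$-manifold $\mathcal C\subset\widetilde S$. On each perforated horosphere, let $\mathcal C$ be the intersection with the faces of $\T$. This is a family of disjoint arcs joining the feet of the tubes.

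On the annulus about $e=(0,\infty)$ use coordinates $(\theta,s)\in(\R/2\pi\Z)\times[-1,1]$. Here $\theta=\arg z$, and $s$ is rescaled distance along $e$, with $s=1$ at the top. Six horospherical arcs end on each boundary circle, at the angles in $\frac\pi3\Z$. Join them by the six disjoint helices
\[
h_j:\quad\theta=\frac{j\pi}{3}+\frac{\pi(1-s)}{6},\qquad j\in\Z/6 .
\]
So $h_j$ runs from angle $j\pi/3$ at the top to angle $(j+1)\pi/3$ at the bottom.

The generators of the stabilizer of $e$ act by $(\theta,s)\mapsto(\theta+2\pi/3,s)$ and $(\theta,s)\mapsto(\pi-\theta,-s)$. They send $h_j$ to $h_{j+2}$ and $h_{2-j}$, respectively. We can therefore transport the helices to all the annuli by $\Gamma_3$, which completes $\mathcal C$. The parity of $j$ gives a $\Gamma_3$-invariant labelling of the helices as \emph{even} or \emph{odd}.

\emph{A component that bounds a disc.}
The element $a$ carries the edge $e$ to $(1,\infty)$. So the horospherical arc at $\infty$ over $[0,1]$ projects to an arc of $S$ joining the top ends of $h_0$ and $h_3$.

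The element $b$ fixes $0$, and
\[
b(\infty)=e^{\pi i/3},\qquad b^{-1}(\infty)=e^{4\pi i/3}.
\]
So the horospherical arc at $0$ from $e$ to $b(e)$ projects to an arc of $S$ joining the bottom ends of $h_0$ and $h_3$.

These two arcs and the images of $h_0$ and $h_3$ form a component $c_0$ of the embedded multicurve $\mathcal C/\Pi\subset S$. Following it once around gives the element $ab^{-1}$. Its trace $2+\omega$ is not real, so it is loxodromic.

Each of the two horospherical arcs, closed up across the foot of the $1$-handle, is a meridian of $K$, because $a$ and $b$ are meridians. Thus $c_0$ is a band sum of two meridians along a $1$-handle of $V$. It is null-homotopic in $V$, so it bounds a disc in $V$ by Dehn's lemma.

\emph{Pushing off the singular set.}
Take a thin $\Gamma_3$-invariant regular neighbourhood of $\mathcal C$ in $\widetilde S$. Its boundary projects to disjoint simple closed curves in $\partial B-\Sigma$. Let $c'\subset S$ be one of the two boundary curves next to $c_0$, and let $c=p(c')$. Like $c_0$, the curve $c'$ is loxodromic and bounds a disc in $V$. It runs alongside an even helix exactly once. The labelling is $\Gamma_3$-invariant, so the covering $c'\to c$ has degree one.
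\end{proof}

\subsection{A disc for every sheet}

\begin{lemma}\label{planar}
There is an embedded disc with twelve holes $F\subset\Int O-\Sigma$ with the following properties.
\begin{enumerate}
\item $p^{-1}(F)$ consists of twelve homeomorphic lifts $F_1,\dots,F_{12}$.
\item There are pairwise disjoint embedded surfaces $F_i^+\subset S^3$, where $F_i^+$ is obtained from $F_i$ by filling its $i$th hole with a disc.
\item The boundary of each hole is loxodromic, and the image of $\pi_1F$ in $\Gamma_3$ is non-elementary and torsion-free.
\end{enumerate}
\end{lemma}

\begin{proof}
Take twelve disjoint annuli in $\partial B-\Sigma$ parallel and close to $c$. Thicken them into $B$ to get disjoint solid tori $U_1,\dots,U_{12}\subset B-\Sigma$. They lift homeomorphically to solid tori $U_i'\subset W$ next to $c'$.

Parallel copies of the disc in Lemma~\ref{seed} give disjoint $2$-handles $H_i\subset V$ attached along the annuli $U_i'\cap S$. The sets $B_i=U_i'\cup H_i$ are disjoint balls, and $B_i\cap W=U_i'$. Choose coordinates with
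\[
B_i=\{|z|\le2\}\times[0,1],\qquad U_i'=\{1\le|z|\le2\}\times[0,1].
\]

Put $q=12!$. In $\Int B_i$ take $q$ horizontal discs of radius $3/2$, and join each to the next by a small half-twisted band at the rim. The result is an embedded disc $D_i$ whose boundary lies in $U_i'$ and winds $q$ times around it. (It is the usual Seifert surface of the closed braid $\sigma_1\cdots\sigma_{q-1}$.) Choose a radial arc $\rho_i$ from $\partial D_i$ to $\{|z|=2\}$ that meets $D_i$ only at its initial point.

Let $B^\circ=\Int B-(\Sigma\cup\bigcup U_i)$. By Lemma~\ref{seed}(1), $p^{-1}(B^\circ)$ is connected and its fundamental group maps onto $\Pi$. Choose $x\in B^\circ$, with preimages $x_1,\dots,x_{12}$. Join $x_i$ to the free end of $\rho_i$ by a path $\tau_i$ lying, except for that end, in $p^{-1}(B^\circ)$. By general position, we may assume that the $p(\tau_i)$ are embedded arcs, disjoint except at $x$.

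Let $F$ be the union of a small disc at $x$, thin bands along the arcs $p(\tau_i\cup\rho_i)$, and the projections of thin collars of the curves $\partial D_i$ in $D_i$. This is a disc with twelve holes. The $i$th hole is bounded by the inner boundary of the $i$th collar.

The boundary of each hole is freely homotopic in $O-\Sigma$ to a $q$th power, so its monodromy in the symmetric group on twelve letters is trivial. This proves (1). It also shows that the image of $\pi_1F$ lies in $\Pi$, and so is torsion-free.

Let $F_i$ be the lift through $x_i$. It contains the collar of $\partial D_i$. Now $p^{-1}(F)\subset W$, and $p$ maps $B_i\cap W$ homeomorphically to $U_i$. So $p^{-1}(F)\cap B_i$ consists only of that collar and the band along $\rho_i$. The surfaces $F_i^+=F_i\cup D_i$ are therefore embedded and pairwise disjoint. This proves (2).

Finally, the holes, based at $x$ along the bands, represent conjugates $g_i$ of $c^{\pm q}$. These are loxodromic. Changing $\tau_2$ by a loop at $x_2$ conjugates $g_2$ by an arbitrary element of a finite-index subgroup of $\Gamma_3$. We may thus choose $\tau_2$ so that $g_1$ and $g_2$ have different axes. They then generate a non-elementary group, which proves (3).
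\end{proof}

\subsection{The link}

\begin{proposition}\label{link}
For every $r\ge1$ there is a framed $r$-component link $\gamma\subset\Int O-\Sigma$ such that:
\begin{enumerate}
\item its components represent loxodromic elements whose axes are pairwise inequivalent under $\Gamma_3$;
\item $J=p^{-1}(\gamma)$, with the lifted framing, is a zero-framed unlink in $S^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R_i\subset\pi_1F$ be the normal closure of the boundary of the $i$th hole. Put $C_1=R_1$ and $C_i=[C_{i-1},R_i]$. These are normal subgroups, and $C_{12}\subset R_1\cap\dots\cap R_{12}$.

A nontrivial normal subgroup of a torsion-free non-elementary Kleinian group is non-elementary, and so has trivial centralizer. Two such subgroups therefore have nontrivial commutator. By Lemma~\ref{planar}(3) and induction, the image of $C_{12}$ in $\Gamma_3$ is non-elementary.

The axes of the loxodromic elements of a non-elementary group do not form a locally finite family, since their endpoint pairs are dense among pairs of limit points. On the other hand, the $\Gamma_3$-orbit of one such axis is locally finite. So we can choose $w_1,\dots,w_r\in C_{12}$ whose images are loxodromic with pairwise inequivalent axes.

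Identify $F$ with a domain in $\R^2$, and let $F^{(i)}\subset\R^2$ be this domain with its $i$th hole filled. Identify a thin product neighbourhood of $F$ in $O-\Sigma$ with $F\times\R$. By Lemma~\ref{planar}(2), its twelve lifts extend to embeddings
\begin{equation}\label{slabs}
F^{(i)}\times\R\longrightarrow S^3,\qquad i=1,\dots,12,
\end{equation}
with disjoint images.

Let $F'\subset F$ be the complement of an open collar of the outer boundary. Choose an arc $\sigma\subset\Int F$ from $y$ to $y'$ with $\sigma\cap F'=\{y\}$. For a smooth loop $w:[0,1]\to F'\cap\Int F$ based at $y$, define
\[
\gamma_w=\{(w(t),t):0\le t\le1\}\ \cup\ (\sigma\times\{0,1\})\ \cup\ (\{y'\}\times[0,1]).
\]
This is an embedded knot in $F\times\R$ representing $w$.

Suppose that $[w]\in R_i$. Then $w$ contracts, through smooth based loops, in $F'$ with the $i$th hole filled. The formula for $\gamma_w$ turns this homotopy into an isotopy from $\gamma_w$ to the boundary of the rectangle $\sigma\times[0,1]$. Hence $\gamma_w$ bounds an embedded disc in $F^{(i)}\times(-1,2)$.

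Let $\gamma$ be the union of the knots $\gamma_{w_1},\dots,\gamma_{w_r}$, translated vertically into disjoint slabs of height $3$. Give each its Seifert framing in $\R^3$. For every $i$, the components of $\gamma$ bound disjoint discs in $F^{(i)}\times\R$, and these discs induce that framing. Applying the embeddings \eqref{slabs} proves (2).
\end{proof}

\section{Proof of Theorem \ref{B}}

Fix $\gamma$ and $J$ as in Proposition~\ref{link}. Twisting along $J$ already gives knots whose exteriors cover orbifolds bounded by $S^2(3,3,3)$. To obtain hyperbolic knots, we pass to the geometric piece containing that boundary. We then check that its other boundary tori still come from an unlink, and that the twisting slopes are compatible with $p$.

\subsection{The hyperbolic piece}
Let $O_\gamma=O-\nu(\gamma)$ and $E_J=E-\nu(J)$. Both $O$ and $E$ are irreducible. Every component of $\gamma$ or $J$ has infinite order, so none lies in a ball or a finite quotient of a ball. Hence $O_\gamma$ and $E_J$ are irreducible. The manifold $E_J$ is not a solid torus, so its boundary is incompressible, and so is that of $O_\gamma$.

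Choose a maximal family of essential toric suborbifolds of $O_\gamma$ as in (F6). Remove an open regular neighbourhood of this family and of $\partial\nu(\gamma)$. Let $Q$ be the component of the remainder that contains $\partial O$. It has at least one other boundary component.

The orbifold $Q$ is not Seifert fibred, because $S^2(3,3,3)$ has no fibration by circles and intervals. Nor is it an $I$-bundle. If it were, it would be $\partial O\times I$, and a member of the family would be boundary-parallel. By (F6), $Q$ is hyperbolic.

Put $N=p^{-1}(Q)$. Each component of $N$ meets the connected surface $p^{-1}(\partial O)=\partial E$. So $N$ is a connected hyperbolic manifold, and $N\to Q$ has degree $12$. Write
\[
\partial N=\partial E\cup T_1\cup\dots\cup T_k .
\]
The tori $T_j$ are incompressible in $E_J$, by the equivariant loop theorem (see \cite[Chapter 3]{BMP}). Each $T_j$ separates $S^3$. Let $Y_j\subset\Int E$ be the closed side away from $N$, and put $Z_j=Y_j-\nu(J)$. The $Y_j$ are disjoint, and their union contains $J$.

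\begin{lemma}\label{types}
Each $Y_j$ is of one of two types:
\begin{enumerate}
\item[(I)] a solid torus that meets $J$, in which every component of $J\cap Y_j$ has nonzero winding number;
\item[(II)] the exterior of a nontrivial knot in $S^3$, lying in a ball in $E$ and disjoint from $J$.
\end{enumerate}
Moreover, $k\ge r$.
\end{lemma}

\begin{proof}
Suppose that $T_j$ is incompressible in the hyperbolic manifold $E$. Then it is parallel to $\partial E$. The product region between them contains $N$. It contains no component of $J$, because these are loxodromic. So the injection $\pi_1N\to\pi_1E_J$ factors through $\Z^2$, which is impossible.

Thus $T_j$ is compressible in the irreducible manifold $E$. It follows that $Y_j$ is a solid torus or lies in a ball in $E$.

If $Y_j$ is a solid torus, it meets $J$ because $T_j$ is incompressible in $E_J$. The winding numbers are nonzero because the components of $J$ are nontrivial in $\pi_1E$. If $Y_j$ is not a solid torus, it lies in a ball and so contains no component of $J$. By Alexander's torus theorem, $S^3-\Int Y_j$ is then a knotted solid torus.

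Components of $J$ in the same solid torus are homotopic to powers of its core, so they have equivalent axes. Proposition~\ref{link}(1) now gives $k\ge r$.
\end{proof}

Let $m_j$ and $l_j$ generate the kernels of
\[
H_1(T_j)\to H_1(Y_j)\qquad\text{and}\qquad H_1(T_j)\to H_1(S^3-\Int Y_j),
\]
respectively. By Mayer--Vietoris they form a basis of $H_1(T_j)$. Choose signs so that $m_j\cdot l_j=1$ for the boundary orientation from $N$. The pair is then determined up to a common sign.

\begin{lemma}\label{unlink}
The manifold $X=N\cup\nu(K)$ is homeomorphic to the exterior of a $k$-component unlink $U$, with meridians $m_j$ and longitudes $l_j$.
\end{lemma}

\begin{proof}
Since $X\subset S^3$, its prime summands embed in $S^3$. They are therefore irreducible, with nonempty boundary made of tori $T_j$. Let $X'$ be one of them, and attach to it those $Z_j$ with $T_j\subset\partial X'$. The result is a connected summand of $X\cup\bigcup Z_j=S^3-\nu(J)$. Since $J$ is an unlink, this summand has free fundamental group.

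Each $T_j$ is incompressible in $Z_j$. If $\partial X'$ were incompressible in $X'$, van Kampen's theorem would give a subgroup $\Z^2$ of this free group. So $X'$ is irreducible and has a compressible boundary torus. It is therefore a solid torus.

Thus $X$ is a connected sum of $k$ solid tori. The compressing disc for $T_j$ lies outside $\Int Y_j$, so its boundary is $\pm l_j$. Since $m_j\cdot l_j=1$, filling along all the $m_j$ gives $S^3$. The cores of the fillings bound disjoint discs and have longitudes $l_j$.
\end{proof}

Let $K'$ be the image of $K$ in this new $3$-sphere. Then $N$ is the exterior of the hyperbolic link $K'\cup U$. For any integers $n_j$, filling $N$ along the slopes $m_j+n_jl_j$ gives a knot exterior in $S^3$.

\subsection{Compatibility of the slopes}
Let $\widehat E\to O$ be the regular cover corresponding to the normal core of $\Pi$ in $\Gamma_3$, and let $G$ be its deck group. It factors through an unbranched regular cover $\widehat E\to E$. Let $\widehat J$ be the preimage of $\gamma$. It is a $G$-invariant framed link.

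The group $G$ permutes the components $\widehat Y$ of the preimage of $\bigcup Y_j$. Suppose that $\widehat Y$ lies over $Y_j$. In type (I), it is a solid torus covering $Y_j$ with some degree $d_j$, which depends only on $j$. In type (II), it maps homeomorphically, because $Y_j$ lies in a ball, and we put $d_j=1$. In both cases $H_1(\partial\widehat Y)$ has a basis $\widehat m,\widehat l$ with
\[
\widehat m\mapsto m_j,\qquad \widehat l\mapsto d_jl_j,\qquad \widehat m\cdot\widehat l=1 .
\]

\begin{lemma}\label{match}
Every $g\in G$ carries the basis $(\widehat m,\widehat l)$ for $\widehat Y$ to the basis for $g\widehat Y$, up to a common sign.
\end{lemma}

\begin{proof}
The map $g$ preserves orientation and the framed link $\widehat J$. So it suffices to describe the lines spanned by $\widehat m$ and by $\widehat l$ using only $\widehat Y$ and the framed link $\widehat J\cap\widehat Y$.

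The class $\widehat m$ generates the kernel of $H_1(\partial\widehat Y)\to H_1(\widehat Y)$. In type (II), $\widehat l$ is the unique slope along which $\widehat Y$ fills to $S^3$, by (F7).

Now consider type (I). Orient the components $J_i$ of $J\cap Y_j$ so that $[J_i]=u_il_j$ in $H_1(Y_j)$ with $u_i>0$. Let $f_i$ be their framing curves. The group $H_1(Z_j)$ is free abelian on $l_j$ and the meridians of the $J_i$. So $f_i-u_il_j$ is a combination of these meridians, and the coefficients are its linking numbers in $S^3$ with the components of $J\cap Y_j$. These linking numbers vanish for $f_i$, because $J$ is a zero-framed unlink. They vanish for $l_j$, because it bounds outside $\Int Y_j$. Hence
\[
\sum_i f_i=u\,l_j\quad\text{in }H_1(Z_j),\qquad\text{where } u=\sum_i u_i>0 .
\]

Let $\widehat Z=\widehat Y-\nu(\widehat J)$, and apply the transfer for $\widehat Z\to Z_j$. The transfer of $l_j$ is $\widehat l$. So $u\,\widehat l$ equals, in $H_1(\widehat Z)$, the sum of the framing curves of all components of $\widehat J\cap\widehat Y$, oriented to wind in the same direction. Up to sign, this sum depends only on the framed link in $\widehat Y$.

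Finally, $H_1(\partial\widehat Y)\to H_1(\widehat Z)$ is injective. Indeed, $H_1(\widehat Z)$ is free abelian on $\widehat l$ and the meridians of the link, and $\widehat m$ maps to the sum of these meridians weighted by the nonzero winding numbers. So the sum of framing curves determines the line spanned by $\widehat l$.
\end{proof}

\subsection{The knots}

\begin{proof}[Proof of Theorem \ref{B}]
Let $T\ne\partial O$ be a boundary component of $Q$. It is the quotient of a torus $\partial\widehat Y$ by its stabilizer in $G$. By Lemma~\ref{match}, this stabilizer acts on $H_1(\partial\widehat Y)$ by $\pm1$. So $T$ is a torus or $S^2(2,2,2,2)$.

For $n\ge1$, the class $\pm(\widehat m+n\widehat l)$ defines a translation $\pm\beta_n(T)\in\pi_1T$. By Lemma~\ref{match}, it does not depend on the choice of $\widehat Y$. Let $Q_n$ be obtained by filling every such $T$ along $\beta_n(T)$. Let $M_n$ be obtained from $N$ by filling every $T_j$ along the primitive class
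\[
m_j+nd_jl_j .
\]
By Lemma~\ref{unlink}, $M_n$ is a knot exterior in $S^3$.

For every $T_j$ over $T$, this filling class maps to $\pm\beta_n(T)$. The piece glued to $T$ has group $\pi_1T/\langle\beta_n(T)\rangle$. Its cover corresponding to the subgroup $\pi_1T_j/\langle\beta_n(T)\rangle\cong\Z$ is the solid torus glued to $T_j$. Hence $N\to Q$ extends to a $12$-fold orbifold cover $M_n\to Q_n$.

All the filling coefficients tend to infinity with $n$. By (F4), after discarding finitely many $n$, the orbifolds $Q_n$ are hyperbolic, each with a single cusp $S^2(3,3,3)$. So the interiors of the $M_n$ are hyperbolic knot complements converging to $S^3-(K'\cup U)$.

A rotation of order $3$ in the cusp group of $Q_n$ commensurates $\pi_1M_n$. It cannot normalize $\pi_1M_n$, because a self-isometry of a knot complement preserves the homological longitude up to sign, whereas this rotation preserves no slope. Thus $M_n$ has hidden symmetries.
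\end{proof}

\begin{proof}[Proof of Corollary \ref{false}]
By (F4), $\vol(M_n)<\vol(N)$ and $\vol(M_n)\to\vol(N)$. So infinitely many of the $M_n$ are distinct, and the conjecture fails for $v=\vol(N)$.

Only finitely many of them are arithmetic, by (F5). A non-arithmetic commensurability class contains only finitely many manifolds of volume less than $v$, since by (F1) these are covers of bounded degree of a single orbifold. Hence the $M_n$ lie in infinitely many classes.

Finally, $N$ has at least $r+1$ cusps, and a hyperbolic manifold with $s$ cusps has volume at least $sv_0$ \cite{Ad}. So $\vol(M_n)>rv_0$ for large $n$, and $r$ was arbitrary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} C. Adams, \emph{Volumes of $N$-cusped hyperbolic $3$-manifolds}, J. London Math. Soc. (2) 38 (1988), 555--565.

\bibitem{BLP} M. Boileau, B. Leeb and J. Porti, \emph{Geometrization of $3$-dimensional orbifolds}, Ann. of Math. (2) 162 (2005), 195--290.

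\bibitem{BMP} M. Boileau, S. Maillot and J. Porti, \emph{Three-dimensional orbifolds and their geometric structures}, Panoramas et Synth\`eses 15, Soc. Math. France, 2003.

\bibitem{CDHMMW} E. Chesebro, J. DeBlois, N. Hoffman, C. Millichap, P. Mondal and W. Worden, \emph{Dehn surgery and hyperbolic knot complements without hidden symmetries}, Int. Math. Res. Not.; arXiv:2009.14765.

\bibitem{CDM} E. Chesebro, J. DeBlois and P. Mondal, \emph{Generic hyperbolic knot complements without hidden symmetries}, arXiv preprint, 2019.

\bibitem{DGH} J. DeBlois, A. Gharagozlou and N. Hoffman, \emph{Knot complements decomposing into prisms}, arXiv:2507.01263.

\bibitem{DM} W. Dunbar and G. R. Meyerhoff, \emph{Volumes of hyperbolic $3$-orbifolds}, Indiana Univ. Math. J. 43 (1994), 611--637.

\bibitem{FGGTV} E. Fominykh, S. Garoufalidis, M. Goerner, V. Tarkaev and A. Vesnin, \emph{A census of tetrahedral hyperbolic manifolds}, Exp. Math. 25 (2016), 466--481.

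\bibitem{GL} C. Gordon and J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989), 371--415.

\bibitem{H1} N. Hoffman, \emph{Small knot complements, exceptional surgeries and hidden symmetries}, Algebr. Geom. Topol. 14 (2014), 3227--3258.

\bibitem{H2} N. Hoffman, \emph{Cusp types of quotients of hyperbolic knot complements}, Proc. Amer. Math. Soc. Ser. B 9 (2022); arXiv:2001.05066.

\bibitem{HMW} N. Hoffman, C. Millichap and W. Worden, \emph{Symmetries and hidden symmetries of $(\epsilon,d_L)$-twisted knot complements}, Algebr. Geom. Topol. 22 (2022), 601--656.

\bibitem{MR} C. Maclachlan and A. Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Graduate Texts in Mathematics 219, Springer, 2003.

\bibitem{Mi} J. Milnor, \emph{Link groups}, Ann. of Math. (2) 59 (1954), 177--195.

\bibitem{M1} P. Mondal, \emph{Hidden symmetries and Dehn surgery on tetrahedral links}, arXiv:2406.08456.

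\bibitem{M2} P. Mondal, \emph{One-cusped Dehn fillings of the sisters of the Whitehead and $6^2_2$ link complements}, arXiv:2607.08764.

\bibitem{NR} W. Neumann and A. Reid, \emph{Arithmetic of hyperbolic manifolds}, in Topology '90, de Gruyter, 1992, 273--310.

\bibitem{Re} A. Reid, \emph{Arithmeticity of knot complements}, J. London Math. Soc. (2) 43 (1991), 171--184.

\bibitem{Ri} R. Riley, \emph{A quadratic parabolic group}, Math. Proc. Cambridge Philos. Soc. 77 (1975), 281--288.

\end{thebibliography}

\end{document}
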